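\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\def\Pic{\mathop{\mathrm{Pic}}\nolimits}
\def\Res{\mathop{\mathrm{Res}}\nolimits}
\def\per{\mathop{\mathrm{per}}\nolimits}
\def\CO{{\mathcal O}}
\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}
\def\CS{{\mathcal S}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\BQ{{\mathbb Q}}
\def\BZ{{\mathbb Z}}
\def\m{{\mathfrak m}}
\def\fa{{\mathfrak a}}

\begin{document}

\begin{abstract}
We prove that every projective K3 surface in characteristic zero contains infinitely many nodal rational curves. If the Picard number is one, there is such a curve in every sufficiently large multiple of the polarization.
\end{abstract}

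\title{Nodal Rational Curves on Arbitrary K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We construct nodal rational curves on K3 surfaces without assuming that the surface is general.

\begin{thm}\label{T1}
Let $S$ be a projective K3 surface over an algebraically closed field of characteristic zero and let $B\subset S$ be a reduced curve. Then $S$ contains nodal rational curves which meet $B$ transversely and have arbitrarily many nodes. In particular, $S$ contains an infinite sequence of rational curves every finite union of which is nodal.
\end{thm}

\begin{thm}\label{T2}
If moreover $\Pic S=\BZ H$ with $H$ ample, then $|nH|$ contains a nodal rational curve transverse to $B$ for every sufficiently large $n$.
\end{thm}

The nodes of an integral curve on a K3 surface can be smoothed independently (see \cite{DS}). So we obtain the following.

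\begin{cor}
Every such $S$ contains integral nodal curves of any given geometric genus and of arbitrarily large degree. If $\Pic S=\BZ H$ and $n$ is large, the Severi variety of integral $\delta$-nodal curves in $|nH|$ is nonempty for all $0\le\delta\le\dim|nH|$.
\end{cor}

Nodal rational curves count once in the formula of Yau and Zaslow \cite{YZ,B}, and they are the usual source of nodal curves of higher genus. Chen showed that a general polarized K3 surface has one in any given multiple of the polarization \cite{C1}, and that all of its rational curves in the primitive class are nodal \cite{C2,C3}. The existence theorem was extended to the generic members of many lattice-polarized families in \cite{CGL2}. These proofs degenerate the surface in its moduli space, so they do not apply to a given surface.

For a given surface one can reduce modulo a prime. This method is due to Bogomolov, Hassett and Tschinkel \cite{BHT} and was developed by Li and Liedtke \cite{LL}. It led to the theorem of Chen, Gounelas and Liedtke that every $S$ contains infinitely many rational curves \cite{CGL1}. It does not control the singularities of the curves, and Chen and Gounelas had to work around this in their construction of families with maximal moduli \cite{CG}. We use the theorem of \cite{CGL1} as an input.

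Here is an outline of the proof. We reduce $S$ modulo a prime at which the Picard number jumps; such primes exist by \cite{SSTT,Tay}. The limiting curve consists of a central tree, twelve outer trees containing curves that do not lift to $S$, and twelve long chains joining them. The $i$-th chain winds $N_i$ times around a fixed cycle of rational curves (Sec.~\ref{s2}). This curve is nonreduced and the outer trees have unknown singularities, so nodality cannot be read off from it.

Instead we vary the $N_i$. The cycle lifts to a Tate curve $\G_m/q^{\BZ}$, and the $i$-th chain lifts to an annulus of modulus about $q^{N_i}$ which spirals around it. We place all these liftings in one analytic family, in which the moduli of the annuli are free parameters (Sec.~\ref{s3} and \ref{s4}). They take the place of the moduli of $S$. By the residue theorem, a singularity other than a node restricts their variation, and a count shows that for most $(N_i)$ there is none (Sec.~\ref{s5}). The residue argument adapts the classical treatment of equisingular deformations (see \cite{DS}).

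We do not prove Chen's conjecture that \emph{all} rational curves on a very general K3 surface are nodal. On an arbitrary K3 surface that statement is false, as cuspidal fibers of elliptic fibrations show.

\medskip\noindent{\bf Conventions.}
\begin{enumerate}
\item A rational curve is an integral curve of geometric genus zero. Two curves meet transversely if they are smooth, with distinct tangents, at each common point.
\item We fix a nonzero $2$-form $\omega$ on $S$.
\item The maximal ideal of a local ring $A$ is $\m$, and $A\langle X\rangle$ is the ring of power series whose coefficients tend to zero.
\end{enumerate}

\section{Reduction of K3 Surfaces and Limiting Trees}\label{s2}

We may assume that $S$ and $B$ are defined over a number field. Indeed, spread them out over a $\overline\BQ$-variety. By \cite{MP} some closed fiber has the same Picard lattice, and we may take $B$ to be reduced on it. A nodal rational curve on this fiber deforms with its class \cite[Theorem 2.11]{CGL1}, and it remains nodal and transverse to $B$.

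\subsection{Crossings}

A \emph{crossing} is a pair of smooth branches of rational curves which meet transversely. A \emph{graph of curves} is a finite connected graph whose vertices are rational curves on $S$ and whose edges are crossings of these curves at distinct points of $S$. Loops are allowed. The half-edges at a vertex are then distinct points of its normalization.

\begin{lem}\label{graph}
There is a graph of curves $\CG$ all of whose vertices have valence at least three.
\end{lem}

\begin{proof}
As in \cite{CG}, we use the logarithmic Miyaoka--Yau inequality. Let $D$ be a union of $c\ge37$ rational curves. Blow up all its singular points, and continue until the reduced total transform $D'$ has simple normal crossings. Let $m_j\ge2$ be the multiplicities of the reduced total transforms at the successive centers, and let $r_x$ be the number of branches of $D$ at $x$. Then
\begin{align*}
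(K+D')^2&=\textstyle\sum(m_j-2)+2\sum(r_x-1)-2c,\\
\chi_{\rm top}(S-D)&=\textstyle 24-2c+\sum(r_x-1).
\end{align*}
The inequality $(K+D')^2\le3\chi_{\rm top}(S-D)$ of \cite{M} becomes
\[
\textstyle\sum(m_j-2)-\sum(r_x-1)\le72-4c.
\]
Each singular point contributes at least $-1$ to the left side, with equality only if its branches are smooth and pairwise transverse. Hence there are at least $4c-72>2c$ such points. Choosing two branches at each, we get a graph with $c$ vertices and more than $2c$ edges. Delete vertices of valence at most two as long as there are any. Some edges survive, and we take a connected component of what is left.
\end{proof}

Fix any such $\CG$. The next lemma is needed only when the reduction of $S$ is uniruled.

\begin{lem}\label{tame}
There are a constant $C$ and a finite union $D$ of rational curves, containing the vertices of $\CG$ and the support of an ample divisor, with the following property. At almost all primes, every smooth rational curve $R$ on the reduction of $S$ which is not the reduction of a curve on $S$ meets $D$ somewhere with multiplicity at most $C$.
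\end{lem}

\begin{proof}
In any characteristic, an effective divisor on a K3 surface is linearly equivalent to a sum of rational curves (Bogomolov--Mumford; see \cite{LL}). So any large enough $D$ contains the support of an ample divisor $H$. Let $u_1,\dots,u_s$ be a basis of the units on $S-D$ modulo constants, and let $Y\subset\G_m^s$ be the closure of the image of $S-D$. The rank $s$ tends to infinity as $D$ grows.

Suppose that $Y$ is a curve or is invariant under a one-dimensional subtorus. Then a group of units of corank at most one comes from a pencil on $S$. If this happened for all $D$ in an increasing sequence, the pencil would be independent of $D$ once $s\ge3$. But a pencil has only finitely many members made of rational curves, so $s$ would be bounded. We may therefore assume that $Y$ is a surface with finite stabilizer. Then the cosets of positive-dimensional subtori contained in $Y$ are not dense \cite{BZ}.

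Let $S^\circ\subset S-D$ be a dense open set which avoids these cosets and on which $(u_i)$ is unramified. The logarithmic Gauss map
\[
\lambda=(d\log u_1:\dots:d\log u_s):\P(T_{S^\circ})\to\P^{s-1}
\]
is quasi-finite, since a curve in $\G_m^s$ with constant logarithmic tangent is a coset. By Zariski's main theorem, for large $C_1$ the bundle $\CO(-H)\boxtimes\CO(C_1)$ on the closure of $\P(T_{S^\circ})$ in $S\times\P^{s-1}$ has no base points over $S^\circ$. This remains true at almost all primes. The curve $R$ meets $S^\circ$, and the forms $d\log u_i|_R$ have at most simple poles, all on $D$. Hence $H\cdot R\le C_1\,\#(R\cap D)$. As $D\cdot R$ is bounded by a fixed multiple of $H\cdot R$, the lemma follows.
\end{proof}

\subsection{The Tate family and the prime}

Fix a cycle in $\CG$, possibly a loop, and let $L$ be the sum of the classes of its vertices. Fix an edge $o$ of the cycle and order its two branches. Choose coordinates $x,y$ at $o$ in which the first branch is $y=0$ and the second is $x=0$, and write $\omega=u(x,y)\,dy\wedge dx$.

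The cycle is a stable map of genus one, so it moves in a one-parameter family (\cite[Theorem 2.11]{CGL1}; compare \cite[Sec.~2]{CG}). All its nodes are smoothed, because a chain of rational curves glued at crossings cannot move. We obtain a family of genus one curves with a local parameter $e$ and a dominant map $\Pi$ from its total space to $S$. Formally it is a Tate curve $\G_m/q^\BZ$, where $q$ is a unit times a power of $e$. Let $w$ be the multiplicative coordinate, normalized to be a parameter on the first branch. We may write the node over $o$ as $wv=e^r$. We have
\[
\Pi^*\omega=dI\wedge d\log w
\]
for a nonzero power series $I(e)$ with $I(0)=0$.

Write $xy=e^sG$ with $G\not\equiv0\bmod e$, say on the first branch. Comparing leading terms in $\omega=u\,d(xy)\wedge d\log x$, we see that $uG\,d\log x$ is a nonzero constant multiple of $d\log w$ on this branch. So $G$ is a unit. It follows that $s=r$ and that $x/w$ and $y/v$ are units. After a formal change of $x,y$ and a rescaling of $\omega$, we have $u(0,0)=1$ and
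\begin{equation}\label{chart}
x=w(1+O(e)),\qquad y=v(1+O(e)),\qquad I=e^r(1+O(e)).
\end{equation}
At the other edges of $\CG$ we also choose coordinates with the branches as axes and with $u(0,0)=1$.

By Tayou's theorem \cite{Tay}, which extends \cite{SSTT}, there are infinitely many primes at which the geometric Picard number of the reduction $S_0$ is larger than that of $S$. We fix such a prime, of large residue characteristic $p$. Large means that the prime is unramified, that $p>\max(11,r)$, that Lemma \ref{tame} applies, and that everything fixed so far has good reduction, including the singularities of $D$ and \eqref{chart}. Two more conditions of this kind appear in Lemmas \ref{rigid} and \ref{bend}. Let $\CS$ be the model of $S$ over a large enough finite unramified extension $W$ of $\BZ_p$.

The obstruction to lifting a line bundle from $S_0$ to $\CS$ lies in $H^2(1+p\CO_\CS)$. The logarithm and Serre duality identify this group with $pW$. So we have a homomorphism
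\[
\per:\Pic S_0\to pW
\]
with kernel $\Pic S$. It is nonzero by the choice of the prime.

\begin{lem}\label{leaves}
There is a nonempty list of rational curves $R_1,\dots,R_m$ on $S_0$, repetitions allowed, with $\per R_j\ne0$ and $\sum\per R_j=0$. If $S_0$ is uniruled, they can be chosen smooth.
\end{lem}

\begin{proof}
The effective cone of $S_0$ is spanned by rational curves. If $S_0$ is uniruled, it has Picard number $22$ and Artin invariant at most $10$. Its Picard lattice then represents $-2$ everywhere locally, hence globally, and so the smooth rational curves span a dense subcone \cite[Chapters 8 and 17]{H}. In either case a multiple of an ample class of $S$ is a sum of curves of the required kind which span $\Pic S_0\otimes\BQ$. Discard those of period zero.
\end{proof}

Choose a $\BQ$-linear function which is nonzero on every $\per R_j$, and call $R_j$ positive or negative according to its sign. Both signs occur.

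\subsection{Limiting trees}\label{trees}

\begin{defn}
A \emph{tree} is a map to $S_0$ from a nodal curve of arithmetic genus zero which is birational on each component and sends the two branches of each node to distinct branches. It may be marked with \emph{ports}. These are smooth points of the domain at which the map parametrizes a branch of an edge of $\CG$.
\end{defn}

A finite subtree of the universal cover of $\CG$ gives a tree, and its unused half-edges can serve as ports. As all valences are at least three, any oriented edge of $\CG$ can be reached from any other without backtracking.

We can therefore find a tree $T_*$ of this kind with twelve ports, numbered $0,\dots,11$, all on the first branch of $o$, and with a port on each side of every node. We call it the \emph{hub}.

Next we construct \emph{caps} $T_0,\dots,T_{11}$. Let $\gamma_0$ be the second half-edge of $o$ and let $\Gamma$ be its vertex. Let $\gamma_2$ be the other half-edge of the cycle at $\Gamma$, and let $\gamma_1$ be a third half-edge there. A cap starts with a copy of $\Gamma$ which carries only a port at $\gamma_0$ and a node at $\gamma_1$. It continues along a non-backtracking path in $\CG$, from which we hang some of the curves $R_j$.

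To hang $R_j$, choose a point of $R_j\cap D$, taking the one given by Lemma \ref{tame} if $S_0$ is uniruled. Join a vertex of $\CG$ to this point by a shortest chain of components of $D$, and add $R_j$ at the end. The chain occupies at most one half-edge of the vertex, so the path can pass through the vertex by two others. We use a new visit for each curve and stop the path at the last one.

Fix a large integer $\mu$. From each of $T_1,\dots,T_{11}$ we hang $p^\mu$ copies of every positive $R_j$, and from $T_0$ we hang $11p^\mu$ copies of every negative $R_j$. Put $a_i=-\per T_i$. Then
\[
a_1=\dots=a_{11}\ne0,\qquad a_0=-11a_1,
\]
and the common value $|a|$ of the $|a_i|$ is as small as we please. At each node of a cap, the side away from the port has nonzero period. The class $\beta=[T_*]+\sum[T_i]$ lies in $\Pic S$.

\begin{lem}\label{rigid}
The hub, the caps and $\Gamma$ are isolated points of the space of stable maps to $S_0$.
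\end{lem}

\begin{proof}
Take a one-parameter deformation and suppose that some component of its image moves. Then $S_0$ is uniruled. By construction the image of each germ of the tree has $\delta$-invariant bounded independently of $p$. By semicontinuity, every branch of the moving curve has $\delta<(p-1)/2$, as $p$ is large. Parametrize the moving curve by a reduced curve in the Hilbert scheme, so that the map from the total space to $S_0$ is separable. A regular curve whose geometric singularities all have $\delta<(p-1)/2$ is smooth, by the local form of Tate's theorem on genus change \cite{Tat,IIL}. So the normalization of the generic member is smooth and $S_0$ is separably uniruled. This is impossible.

Hence the image is constant. No node can be smoothed or moved, since its two branches have distinct images. So the deformation is trivial.
\end{proof}

Theorems \ref{T1} and \ref{T2} will follow from the next statement, which holds for any of the above choices.

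\begin{thm}\label{T3}
For every sufficiently large $n$ divisible by $p$, the system $|\beta+nL|$ contains a nodal rational curve transverse to $B$.
\end{thm}

\section{Deformation of a Tree}\label{s3}

In this section we lift trees with prescribed poles at their ports. Let $O$ be the ring of integers of a large enough finite extension of $W[1/p]$ and let $\pi$ be a uniformizer. We write $O'$ for the ring of integers of any further finite extension.

\begin{defn}
A \emph{lifting} of a tree over an Artinian local $O$-algebra $A$ is a flat deformation $Z$ of its domain, together with a deformation $f:Z-\{\text{ports}\}\to\CS$ of the map, subject to the following condition. At a port on the branch $y=0$, the function $f^*x$ is regular, hence is a local coordinate. We can then write
\[
f^*y=g(x)+P(x),\qquad g\in\m[[x]],\quad P\in x^{-1}\m[x^{-1}],
\]
and we call $g$ and $P$ the regular and polar parts. On the branch $x=0$ we exchange $x$ and $y$. Over a complete local ring we pass to the limit.
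\end{defn}

The \emph{flux} at a port is the residue of the pullback of a primitive of $\omega$. On the branch $y=0$ it is
\[
\Res_x\Big(\int_g^{g+P}u(x,y)\,dy\Big)dx.
\]
On the other branch it is given by the same formula with $x,y$ exchanged and the sign reversed. It is defined in both cases of the following lemma.

\begin{lem}\label{flux}
Let $\fa\subset A$ contain the coefficients of all polar parts. Suppose that $\fa^2=0$, or that $A=O'$ and $\fa=pO'$. Then the sum of the fluxes is the obstruction to extending the line bundle $\CO(f_*Z)$ from $A/\fa$ to $A$. In the second case it is therefore the period of the tree.
\end{lem}

\begin{proof}
Away from the crossings $f$ is finite, and $f_*Z$ is a Cartier divisor. This extends the bundle to the complement of the crossings. Near a crossing, the branch at a port has the equation $y-g-P$ where $x\neq0$, and it is empty where $y\ne0$. Dividing by $y-g$, we find that the extended bundle is given on the punctured formal neighborhood by the product of the cocycles $1-P/(y-g)$. The obstruction in $H^2(1+\fa\CO)$ is the sum of the images of these local cohomology classes. Take logarithms and apply Serre duality. Each port contributes the double residue of $\log(1-P/(y-g))\,\omega$, which is its flux up to a universal sign. We absorb the sign in the definition of $\per$.
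\end{proof}

Extensions of line bundles are unique, since $H^1(\CO_{S_0})=0$. So the fluxes add up to zero whenever the class of the tree extends to $A$.

\begin{prop}\label{exist}
Let $\Lambda$ be a power series ring over $O$ and let $\epsilon\in\m_\Lambda$. Take finitely many of the trees of Lemma \ref{rigid}, with ports, whose classes extend to $\Lambda/\epsilon$. Distinguish one port on each. For every port let $\Psi$ be a polar part which is $\epsilon$ times a power series over $\Lambda$ in the coefficients of all the regular parts. Consider the liftings with
\[
P=\Psi+\rho/x\ \text{ at the distinguished ports},\qquad P=\Psi\ \text{ at the others},
\]
where each $\rho\in\m$ is free and $x$ is the coordinate along the branch. They are parametrized by a nonzero finite flat $\Lambda$-algebra $\CH$, and each $\rho$ lies in $\epsilon\CH$.
\end{prop}

\begin{proof}
In a small extension the value of $\Psi$ does not depend on how the regular parts are lifted, because $\epsilon$ kills the kernel. Once the polar parts are prescribed, local extensions at a port exist and form a torsor under the normal bundle, as they do for a map without poles. So the tangent and obstruction spaces are those of the stable maps, with one more tangent direction for each $\rho$. A stable map of genus zero to a K3 surface has virtual dimension $-1$. Hence $\CH$ is a quotient of some $\Lambda[[t_1,\dots,t_d]]$ by $d$ equations.

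Lemma \ref{flux}, applied to one tree over $\CH/(\epsilon,\rho^2)$, gives $\rho\in(\epsilon,\rho^2)$. So $\rho\in\epsilon\CH$. Therefore $\CH/\m_\Lambda\CH$ parametrizes stable maps to $S_0$, and it is Artinian by Lemma \ref{rigid}. Thus $\CH$ is a finite complete intersection over $\Lambda$.
\end{proof}

We also need the first-order position of one component.

\begin{lem}\label{bend}
Consider a lifting over $O'$ of $\Gamma$ with two ports $\gamma_0$ and $\gamma$. In the coordinates $t$ along the two branches, suppose that the polar parts are congruent to $\alpha/t$ modulo $\alpha\m$ and to $\alpha'/t$ modulo $\alpha'\m$, where $\alpha\neq0$. Then the regular part at $\gamma_0$ satisfies
\[
g(0)\equiv\alpha\,c(\gamma)\pmod{\alpha\m},
\]
where $c(\gamma)$ depends only on $\gamma$, and $c(\gamma_1)\not\equiv c(\gamma_2)\bmod\m$.
\end{lem}

\begin{proof}
Lemma \ref{flux}, applied modulo $(\alpha,\alpha')^2$, shows that $|\alpha'|=|\alpha|$. Apply Proposition \ref{exist} over $O'[[s]]$, with the given polar parts multiplied by $s/\alpha$ and with $\gamma$ distinguished. Our lifting is a point of $\CH$ over $s=\alpha$. The degree $d$ of $\CH$ is the length of the space of stable maps at $\Gamma$. As $p$ is large, $d<p$ and $\Gamma$ is the only stable map to $S$ with this reduction. So $g=0$ at every point over $s=0$.

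At a general point with $|s|\le|\alpha|$, the form $\theta=\omega(\partial_sf,df)$ is regular away from the ports. At each port it equals $\pm u\,\partial_s(g+P)\,dt$. If its norm were greater than $1$, its normalized reduction would be a nonzero form on $\P^1$ with at most one simple pole, at $\gamma$. This is absurd. Hence $\pm\theta$ reduces to the form $\theta_\gamma$ with simple poles at $\gamma_0,\gamma$ and residue $1$ at $\gamma_0$. Let $c=c(\gamma)$ lift the constant term of $\theta_\gamma/(u\,dt)$ at $\gamma_0$. The form $\theta_{\gamma_1}-\theta_{\gamma_2}$ has no zeros, so $c(\gamma_1)\not\equiv c(\gamma_2)$.

The function $G=g(0)-cs$ vanishes over $s=0$, and $|\partial_sG|<1$ at the points just considered. Let $M$ be the maximum of $|G|$ over the disk $|s|\le|\alpha|$, and suppose that $M>0$. The traces $\sigma_j$ of $G^j$ lie in $sO'[[s]]$, and $\|\sigma_j'\|<M^{j-1}$ on this disk. So the terms of $\sigma_j$ of degree less than $p$ have norm less than $|\alpha|M^{j-1}$, and the others have norm at most $|\alpha|^p$. By Newton's identities, $M^j\le\|\sigma_j\|$ for some $j\le d<p$. Hence $M<|\alpha|$.
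\end{proof}

\section{Deformation around the Tate Curve}\label{s4}

We now join each cap to the hub by an annulus which depends on two parameters $z$ and $\nu$.

\subsection{Construction of the annuli}

Fix $i$, write $a=a_i$, and choose an $r$-th root of $a$ in $O$. Define $\eta$ by $I=a(1+\eta)$. Since $a$ is small and $p\nmid r$, \eqref{chart} gives
\begin{equation}\label{eta}
e\in\pi O[[\eta]],\qquad e^r/a\equiv1+\eta\bmod\pi,\qquad q/q_i\in1+\eta O[[\eta]],
\end{equation}
where $q_i$ is the value of $q$ at $\eta=0$. The value $|q_i|$ does not depend on $i$. Put $\ell(\eta)=\log(q/q_i)$. We regard $\Pi$ as an analytic map from $\{|\eta|<1\}\times\G_m$ to $S$. It is invariant under $w\mapsto qw$, and $\Pi^*\omega=a\,d\eta\wedge d\log w$.

Let $g$ and $g'$ be the regular parts at the $i$-th port of the hub and at the port of $T_i$. For the moment treat their coefficients, $z$ and $\nu$ as indeterminates, and let $A$ be the completed local ring they generate over $O$. The series $U(\eta)=(e^r/a)\exp(\nu\ell(\eta))$ is a unit of $A\langle\eta/p\rangle$. Consider the surface
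\begin{equation}\label{surf}
XX'=z\,U(\eta),
\end{equation}
with the $2$-form $a\,d\eta\wedge d\log X=-a\,d\eta\wedge d\log X'$. In it consider the annuli
\[
\eta=\eta_0+h(X)+h'(X'),\qquad |X|\le1,\ |X'|\le1,
\]
where $\eta_0\in pA$, $h\in pXA\langle X\rangle$ and $h'\in pX'A\langle X'\rangle$.

Eliminating one variable, we can expand $\eta$ as a Laurent series in $X$ or in $X'$. The coefficients of $X^{-n}$ and $X'^{-n}$ are divisible by $z^n$. The two constant terms agree, because $\eta\,d\log U(\eta)$ has no residue. Modulo $z$ the expansions are $\eta_0+h$ and $\eta_0+h'$. By successive approximation, there is exactly one annulus with constant term zero and with prescribed positive parts $\eta_+$ and $\eta'_+$. We call it the \emph{central annulus}.

Put $\Xi=pX$ and $\Xi'=pX'$, and take $\eta_+\in\Xi A\langle\Xi\rangle$ and $\eta'_+\in\Xi'A\langle\Xi'\rangle$ with coefficients in $\m$. The annulus then extends, as a graph at each end, to $|\Xi|\le1$, $|\Xi'|\le1$. We map its first end to $S$ by $\Pi$ with $w=a\Xi$, and its second end by $\Pi$ with $v=a\Xi'$. By \eqref{chart} and \eqref{eta}, on the first end
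\begin{equation}\label{change}
x/a=\Xi\,(1+O(\pi)),\qquad xy/a=1+\eta+O(\pi),
\end{equation}
where the errors are $\pi$ times power series over $O$ in $\eta$, $a\Xi$ and $\Xi^{-1}$. So this end is a graph $xy/a=\sum\kappa_n\xi^n$ over $\xi=x/a$, and $\sum\kappa_n\xi^n\equiv1+\eta(\xi)\bmod\pi$. We require that
\begin{equation}\label{match}
\sum_{n>0}\kappa_n\xi^n=\xi\,g(a\xi),
\end{equation}
and we impose the same condition on the second end, with $y$ and $g'$. Modulo $\pi$ the left sides are $\eta_+$ and $\eta'_+$. So these equations have a unique solution $(\eta_+,\eta'_+)$, again by successive approximation.

Now \eqref{match} says that the first end continues through the residue polydisk of $o$ as the graph
\begin{equation}\label{neck}
y=g(x)+\Psi(x),\qquad\Psi=\sum_{n\ge0}\kappa_{-n}(a/x)^{n+1},
\end{equation}
over $|a|<|x|<1$. We call this graph a \emph{neck}. The second end gives another neck and a polar part $\Psi'$. Both $\Psi$ and $\Psi'$ are divisible by $a$, hence by $p$.

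The pullback by $\Pi$ of a primitive of $\omega$ near $o$ differs from $I\,d\log w$ by a closed form. The residue of this form is constant and vanishes at $e=0$. As $\eta$ has constant term zero, the two necks have fluxes $a$ and $-a$.

\subsection{Patching}

Apply Proposition \ref{exist} to the hub and the caps, with these polar parts, with $\epsilon=p$, and with
\[
\Lambda=O[[z_0,\nu_0,\dots,z_{11},\nu_{11}]].
\]
Take an $O'$-point of $\CH$. On each tree the fluxes of the necks add up to the period, since $\sum a_i=0=\per T_*$ and $-a_i=\per T_i$. The extra polar term changes one flux by $\rho$ times a unit. So $\rho=0$ by Lemma \ref{flux}. We replace $\CH$ by its reduced quotient, on which every $\rho$ vanishes.

Suppose that all $z_i\ne0$. The lifted trees, the necks and the extended annuli agree along their formal boundaries. Formal patching \cite{HS} assembles them into a proper semistable formal curve of arithmetic genus zero. Let $C$ be its generic fiber. The part of $C$ beyond the $i$-th port of the hub is the $i$-th \emph{leg}. It consists of two necks, an annulus and a cap.

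\begin{thm}\label{T4}
The curve $C$ has the following properties.
\begin{enumerate}
\item It is isomorphic to $\P^1$. In a suitable coordinate its legs are disjoint open disks whose chordal radii are bounded below independently of the point of $\CH$.
\item Let $N_0,\dots,N_{11}$ be large multiples of $p$ and suppose that
\begin{equation}\label{actual}
z_i=q_i^{N_i}/(p^2a_i),\qquad\nu_i=N_i.
\end{equation}
Then the maps on the pieces patch to a morphism $f:C\to S$ of class $\beta+(\sum N_i)L$.
\item If $|z_i|<|pa|$, then on the circle $|X'|=1$ of the $i$-th central annulus we have $\eta=\lambda X'(1+\varepsilon)$, where $\lambda$ is a constant, $|\lambda|=|pa|$ and $\|\varepsilon\|<1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Every node of a cap is smoothed, since otherwise the side away from the port would lift to $S$ and have period zero. Let $s$ be the smoothing parameter of a node of the hub. The side without port $0$ has $k$ ports, where $1\le k\le11$. Lemma \ref{flux}, applied to this side over $O'/(s,a_1^2)$, gives $ka_1=0$ in that ring. So $|s|\ge|a|$. Thus $C$ is smooth. In a coordinate adapted to one component of the hub, each leg has radius at least $|a|^m$, where $m$ is the number of nodes of the hub.

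(2) Under \eqref{actual}, equation \eqref{surf} says that the coordinates $w$ at the two ends differ by the factor $q^{N_i}$. So the two maps given by $\Pi$ agree on the annulus. We get an analytic, hence algebraic, map $C\to S$. The annulus is a graph over $|q|^{N_i}\le|w|\le|a|$, so its reduction covers each component of the cycle $N_i$ times.

(3) We compare the second end with the elliptic curve $E=\{\eta=0\}$. Both the cap and $E$ restrict to liftings of $\Gamma$ with two ports. The ports are $\gamma_0,\gamma_1$ for the cap and $\gamma_0,\gamma_2$ for $E$. A smoothing of a crossing with parameter $\alpha'$ has a polar part of the form allowed in Lemma \ref{bend}, and at $\gamma_0$ we have $\alpha=a_i$ in both cases. Hence the regular parts at $\gamma_0$ satisfy $|g'(0)-g'_E(0)|=|a|$.

By \eqref{change}, the series $\sum\kappa_n\xi^n$ of the two curves differ by $\eta+O(\pi\|\eta\|)$, where the norm is taken on $|\Xi'|=1$. By \eqref{match}, the positive part of this difference is $\xi\,(g'-g'_E)(a_i\xi)$. Its first coefficient has absolute value $|a|$ and the others are smaller. The nonpositive part of $\eta$ has norm at most $|z_i|$. So the coefficient of $\Xi'$ in $\eta'_+$ has absolute value $|a|$ and the others are smaller. Now put $\Xi'=pX'$.
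\end{proof}

Since $\CH$ is finite and surjective over $\Lambda$, it has a point over each parameter value \eqref{actual}.

\section{Deformation around a Singularity}\label{s5}

\subsection{A residue estimate}

Let $\Sigma$ denote $S$, the smooth locus of $B$, or a singular point of $B$.

\begin{defn}
A \emph{defect} of $f:\P^1\to S$ is a set of distinct points $t_1,\dots,t_s$, where $1\le s\le3$, with a common image in some $\Sigma$ and with the following property. There are tangent vectors $\mathbf v_k$ at $t_k$, not all zero, such that $\sum df(\mathbf v_k)$ is $\omega$-orthogonal to the tangent space of $\Sigma$.
\end{defn}

A map without defects is an immersion with no tangent branches and no triple points. So it is the normalization of a nodal curve, and this curve is transverse to $B$.

Consider a point of $\CH$ which satisfies \eqref{actual}, and a defect of its map $f$. A leg is \emph{occupied} if it contains some $t_k$. A first-order deformation $\delta$ of the point of $\CH$ and of the $t_k$ is \emph{admissible} if it fixes $z,\nu$ on the occupied legs and the $t_k$ keep a common image in $\Sigma$.

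\begin{thm}\label{T5}
There is a constant $c_1$ with the following property. If all $N_i$ are large, then for every unoccupied leg $i$, with at most four exceptions, all admissible deformations satisfy
\begin{equation}\label{est}
|\delta z_i|\le c_1\max\Big(\max_{j\ne i}|\delta z_j|,\ \max_j|z_j|^{3/2}|\delta\nu_j|\Big).
\end{equation}
\end{thm}

\begin{proof}
The form $\theta=\omega(\delta f,df)$ is regular on each piece of $C$ and does not depend on the parametrization. On a central annulus we get two such forms, one from the coordinates $(\eta,X)$ and one from $(\eta,X')$. Differentiating \eqref{surf}, we find that their difference is
\[
-a_j\big(\delta z_j/z_j+\ell(\eta)\,\delta\nu_j\big)\,d\eta.
\]
It vanishes on the occupied legs.

Let $\varphi$ be a rational function on $C$ whose only poles are simple poles at the $t_k$, with residues $\mathbf v_k$. It is nonconstant and has degree at most three. If $V$ is the velocity of the common image point, then
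\[
\sum\Res_{t_k}\varphi\theta=\omega\Big(V,\sum df(\mathbf v_k)\Big)=0.
\]
Write $\Res_j$ for the residue along the $j$-th central annulus. The residue theorem gives
\begin{equation}\label{res}
\sum_{j\text{ unoccupied}}a_j\Big(\frac{\delta z_j}{z_j}\Res_j\varphi\,d\eta+\delta\nu_j\Res_j\varphi\,\ell(\eta)\,d\eta\Big)=0.
\end{equation}

Use the coordinate of Theorem \ref{T4}(1). The radii of the legs, and hence their mutual distances, are at least some fixed $c>0$. Scale $\varphi$ and add a constant so that $\varphi=F/G$, where $F$ and $G$ are integral forms of degree at most three with linearly independent reductions. Their Wronskian $Q$ has degree at most four, and its reduction is nonzero because $p>3$.

Let $\tau$ be an affine coordinate which maps the unoccupied leg $j$ onto the open unit disk and vanishes at a point of the cap. Write $\varphi=\sum\varphi_{j,n}\tau^n$. On this leg $|G|\ge c^3$, so $|\varphi_{j,n}|\le c^{-3}$. Also $|\varphi_{j,1}|\ge c|Q|$, where $Q$ is evaluated at $\tau=0$. By Lagrange interpolation, $|Q|\ge c^4$ at one of any five of these points. So $|\varphi_{j,1}|\ge c^5$ with at most four exceptions.

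On the central annulus $|\tau|=|paX|$. Write $\eta=\sum\eta_n\tau^n$ there. Estimating on the circle $|X'|=1$, we get $|\eta_{-n}|\le|z_j|^n$, and Theorem \ref{T4}(3) gives $|\eta_{-1}|=|pa|^2|z_j|$. Therefore
\[
\Res_j\varphi\,d\eta=-\varphi_{j,1}\eta_{-1}+O(|z_j|^2).
\]
This is always $O(|z_j|)$. Outside the four exceptions its absolute value is at least a fixed multiple of $|z_j|$.

We compute the other residue on the circle $|X|=|z_j|^{1/2}$. There $\eta$ and $\varphi-\varphi_{j,0}$ are $O(|z_j|^{1/2})$, and so is $\ell(\eta)$, since $\ell(0)=0$. Hence $\Res_j\varphi\,\ell(\eta)\,d\eta=O(|z_j|^{3/2})$. Now \eqref{est} follows from \eqref{res}.
\end{proof}

\subsection{A basic result on subanalytic sets}

We need to pass from \eqref{est} to a statement about the discrete parameters $N_i$. Recall that the subanalytic subsets of the powers of $O'$ are the sets that are first-order definable from convergent power series \cite{DD}.

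\begin{prop}\label{suban}
Let $Y\subset O'^{\,l}\times O'\times O'^{\,m}$ be subanalytic, with coordinates $(b,z,y)$. There is a constant $c_2$ with the following property. For each $b$, and for all but at most $c_2$ of the absolute values taken by $z$ on the fiber $Y_b$, there are a point $z^*$ of that absolute value and a differentiable function $y(z)$ near $z^*$ such that
\[
(b,z,y(z))\in Y\quad\text{and}\quad|z^*\,y_k'(z^*)|\le c_2|y_k(z^*)|\ \text{ for all }k.
\]
\end{prop}

\begin{proof}
By \cite{DD}, the projection of $Y$ to the $(b,z)$-space has a subanalytic section $y(b,z)$ over its image. We apply cell decomposition with the Jacobian property \cite{CCL,CHRV}. It gives a number $\epsilon>0$ and, for each $b$, a set $\Delta_b\ni0$ of bounded cardinality, with the following properties. A ball around $z$ of radius $\epsilon\,\mathrm{dist}(z,\Delta_b)$ lies in the domain of the section if it meets it. On such a ball each $y_k$ is differentiable, $|y_k|$ is constant, and
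\[
|y_k(z)-y_k(z')|=|y_k'(z)|\,|z-z'|.
\]
If $|z^*|$ is not the absolute value of an element of $\Delta_b$, then $\mathrm{dist}(z^*,\Delta_b)=|z^*|$, and the inequality follows.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $n$ be a large multiple of $p$. Consider the tuples of multiples of $p$ with
\[
4^{i-13}n\le N_i\le\tfrac43\,4^{i-13}n\quad(1\le i\le11),\qquad N_0=n-\sum_{i\geq1}N_i.
\]
Their number is at least a fixed multiple of $n^{11}$. In the order $N_1,\dots,N_{11},N_0$, each is at least three times the one before. So $|z_j|\le|z_i|^2$ whenever $j$ comes after $i$. For each tuple choose a point of $\CH$ over \eqref{actual}. Its map $f$ has class $\beta+nL$. We show that only $O(n^{10})$ of these maps have a defect.

We first describe the defects by equations which do not depend on the $N_i$. The family of curves $C$ is covered by finitely many pieces given by power series. These are affine parts of the trees, the necks, the two outer parts of each extended annulus, and the central annuli. On all but the last the map to $S$ is given by fixed analytic formulas. The image of a point of the $i$-th central annulus is $\Pi(\eta,w_0)$, where $|q_i|\le|w_0|\le1$ and
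\[
pa_iX=w_0\,\zeta\exp(k\,\ell(\eta)),\qquad\zeta=q_i^k,
\]
for an integer $0\le k\le N_i$. We treat $\zeta$ and $k$ as additional variables.

The \emph{type} of a defect records $\Sigma$, the pieces containing its points, and a chart of $S$ containing their image. There are finitely many types. For each type let $\mathfrak Y$ be the analytic set whose points consist of a point of $\CH$, the additional variables, and points of the given pieces with a common image in $\Sigma$. Let $b_0$ be the list of the additional variables and of the parameters $z,\nu$ of the occupied legs.

We may work over a single $O'$. Indeed, the chosen points of $\CH$ have bounded degree over $O$. If $f$ is birational onto its image, it has finitely many defects, since its degree exceeds that of $B$. If not, it has a finite nonempty set of ramification points, and these are defects. The finite fibers of a rigid subanalytic family have bounded cardinality \cite{LR}. So if $f$ has a defect, it has one of bounded degree. Finally, a $p$-adic field has only finitely many extensions of bounded degree.

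Fix a type and an unoccupied leg $i\ge1$. Let $Y\subset\mathfrak Y(O')$ be the set of points such that
\begin{enumerate}
\item $z_i\ne0$, and $|z_j|\le|z_i|^2$ for all $j$ after $i$;
\item \eqref{est} holds for all Zariski tangent vectors of $\mathfrak Y$ which fix $b_0$.
\end{enumerate}
This set is subanalytic. Let $b$ consist of $b_0$ and of the $(z_j,\nu_j)$ with $j$ before $i$. Apply Proposition \ref{suban} with $z=z_i$. The tangent vector to a curve given by that proposition fixes $b$ and satisfies
\[
\delta z_i=1,\qquad|\delta z_j|\le c_2|z_j|/|z_i|,\qquad|\delta\nu_j|\le c_2/|z_i|.
\]
So \eqref{est} gives $1\le c_1c_2|z_i|^{1/2}$. As the valuation is discrete, we conclude that $|z_i|$ takes a bounded number of values on each fiber $Y_b$.

Now for each tuple whose map has a defect, choose one defined over $O'$ and record
\begin{enumerate}
\item its type, and the set of exceptional legs in Theorem \ref{T5};
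\item the $N_i$ of the occupied legs, of which there are at most three;
\item the integers $k$, of which there are at most three;
\item the $N_i$ of the exceptional legs, of which there are at most four.
\end{enumerate}
There are $O(n^{10})$ possible records. Let $i\ge1$ be one of the remaining legs. By Theorem \ref{T5}, the defect is a point of the corresponding set $Y$. The record and $N_1,\dots,N_{i-1}$ determine $b$, so they leave a bounded number of possibilities for $|z_i|$, hence for $N_i$. By induction on $i$, each record belongs to a bounded number of tuples.

Thus for large $n$ some map has no defect. The existence of such a map is unaffected by extension of the algebraically closed ground field, so Theorem \ref{T3} is proved.

\subsection{Completion of the Proofs of Theorems \ref{T1} and \ref{T2}}

The curve given by Theorem \ref{T3} has $(\beta+nL)^2/2+1$ nodes. This number is nonnegative for all large $n$ divisible by $p$. If it were bounded, we would have $L^2=\beta\cdot L=0$. The class $L$ is that of a moving curve, so our curves would lie in fibers of an elliptic fibration. This is impossible, as they are integral and their degrees are unbounded. This proves the first assertion of Theorem \ref{T1}. The second follows by induction, taking $B$ to be the union of the curves already found.

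Suppose that $\Pic S=\BZ H$, and let $\Gamma_H\in|H|$ be a rational curve. By Theorem \ref{T1} there is a nodal rational curve $\Gamma\in|mH|$, with $m$ large, which meets $\Gamma_H$ transversely. Take $\CG$ to be the graph with vertices $\Gamma$ and $\Gamma_H$ whose edges are the nodes of $\Gamma$ and the points of $\Gamma\cap\Gamma_H$. Take the cycle to be a node of $\Gamma$, so that $L=mH$.

In \ref{trees} we may let the path of $T_0$ run many times around this loop with nothing attached. A step from $\Gamma$ to $\Gamma$ in this part of the path can be replaced by two steps through $\Gamma_H$. This adds $H$ to $\beta$ and changes no period. So Theorem \ref{T3} holds with $\beta+jH$ in place of $\beta$ for each $0\le j<pm$. The resulting classes include all large multiples of $H$, and Theorem \ref{T2} follows.

\end{document}
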